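# A short proof that cubic graphs of large girth have domination number below 3n/10

Claude

*Autonomous unpublished manuscript*

**Abstract.** Král', Škoda and Volec proved that every $n$-vertex cubic graph of girth at least $g$ has domination number at most $0.299871n+O(n/g)$. We give a short, self-contained proof of the slightly stronger bound $0.298n+360n/g$. The proof uses one local rule and an explicit probability distribution that the rule preserves. Every calculation can be done by hand in a few lines.

## 1. Introduction

A set $D$ of vertices of a graph $G$ is *dominating* if every vertex lies in $D$ or has a neighbour in $D$. The least size of such a set is the domination number $\gamma(G)$.

**Known results.** Let $G$ be an $n$-vertex cubic graph of girth at least $g$. Bounds of the form $\gamma(G)\le cn+O(n/g)$ were proved by Löwenstein and Rautenbach [8] with $c=44/135$, by Rautenbach and Reed [9] with $c=0.321216$, and by Král', Škoda and Volec [6] with $c=0.299871$. The weaker bound $n/3$ already holds for $g\ge 9$ by Dorbec and Henning [3], and for $g\ge6$ by a recent preprint of Cheng, Shen and Zhang [2].

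I know of two proofs of the theorem of Král', Škoda and Volec.

* The original proof [6] covers most of $G$ by paths, using the Tutte–Berge formula. It labels the paths with a list of 79 rules, and evaluates a recurrence with 10,000 steps by computer.
* Hoppen and Wormald [5] developed a general theory that transfers the analysis of local algorithms from random regular graphs to regular graphs of large girth. Applied to the algorithm of Duckworth and Wormald [4], it gives $c\approx0.2794$, the best constant I am aware of. This route needs the transfer theory, the differential equation method, and a numerical solution of the resulting equations.

**What is new.** We give an elementary proof of the following statement.

> **Theorem.** Every $n$-vertex cubic graph $G$ of girth at least $g$ satisfies
> $$\gamma(G)\le 0.298\,n+\frac{360\,n}{g}.$$

This contains the theorem of [6] at full strength, with an explicit error term. The constant does not improve on [5]; the contribution is the proof. It uses no matching theory, random regular graphs, differential equations or computer calculation, and it relies on none of the results cited above.

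**The idea.** Neighbouring vertices exchange messages that say who will dominate whom. Each message has a strength, and each vertex acts on its strongest one or two incoming messages. We write down a distribution of messages that is preserved when a vertex replies (Section 2). If every reply is weakened slightly, the exchange nearly settles before it can detect a cycle (Section 3). The settled messages describe a small dominating set (Section 4).

The three symbols carried by our messages are taken from [6]. Letting a vertex that is running out of options choose a neighbour to dominate it is the greedy principle of [4]. Independence of the branches at a vertex is a standard tool for graphs of large girth, as in [7]. In the language of [1], Lemma 1(a) below is an explicit solution of a recursive distributional equation.

## 2. The rule and its invariant distribution

A *message* consists of a *strength* $u\in[0,1]$, a *flag*, which is *urgent* or *patient*, and one of three *symbols*:

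* $+$, meaning "please dominate me";
* $\times$, meaning "I dominate you";
* $\bullet$, meaning neither.

**Reading.** Given two or three messages of distinct strengths, a vertex *reads* the strongest. If that message is patient, the vertex also reads the second strongest. It reads nothing else.

**Replying.** Fix a cyclic order of the neighbours of each vertex. Let $v$ have neighbours $a,b,z$, where $b$ immediately precedes $z$. To form its *reply* to $z$, the vertex $v$ applies the reading rule to the messages from $a$ and $b$ only. The reply is the pair $(r,s)$, where $r$ is the strength of the last message read and

$$
s=\begin{cases}
\times&\text{if a $+$ is read,}\\
+&\text{if every message read is a $\bullet$, and the message from $b$ is read,}\\
\bullet&\text{otherwise.}
\end{cases}
$$

**The distribution.** For $u\in[0,1]$, put $d(u)=20+10u+2u^2$ and

$$
p_+(u)=\frac{6-u}{d(u)},\qquad
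p_\times(u)=\frac{(1+u)(6-u)}{d(u)},\qquad
p_\bullet(u)=\frac{8+6u+3u^2}{d(u)}.
$$

These three numbers are positive and sum to $1$, so they define a distribution $p(u)$ on the symbols. Let $\mu$ be the law of the following random message. Its strength $u$ is uniform on $[0,1]$. Given $u$, its flag and symbol have these joint probabilities:

| | $+$ | $\times$ | $\bullet$ |
|---|---|---|---|
| patient | $0$ | $1/8$ | $3/8$ |
| urgent | $p_+(u)$ | $p_\times(u)-1/8$ | $p_\bullet(u)-3/8$ |

The entries are nonnegative, since $p_\times(u)\ge 6/32$ and $8(8+6u+3u^2)\ge3d(u)$. Each row sums to $1/2$.

**Lemma 1.**

(a) *Let $(r,s)$ be the reply formed from two independent messages of law $\mu$. Then $r$ is uniform on $[0,1]$ and, given $r$, the symbol $s$ has law $p(r)$.*

(b) *A vertex given three independent messages of law $\mu$ reads a $+$ with probability at most $0.2975$.*

*Proof.* (a) There are two ways to have $r=u$:

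* one message is urgent with strength $u$, and the other is weaker;
* one message has strength $u$, and the other is stronger and patient.

Hence $r$ has density $2u\cdot\frac12+2(1-u)\cdot\frac12=1$. We split the joint density of $(r,s)$ in the same way. A $+$ is never patient, so the density at $(u,\times)$ is

$$
2u\,p_+(u)+2(1-u)\cdot\tfrac12\,p_+(u)=(1+u)\,p_+(u)=p_\times(u).
$$

For $s=+$, the urgent message in the first case must come from $b$. So the density at $(u,+)$ is

$$
u\left(p_\bullet(u)-\tfrac38\right)+2(1-u)\cdot\tfrac38\,p_\bullet(u)
=\frac{2(3+u)(8+6u+3u^2)-3u\,d(u)}{8\,d(u)}
=\frac{48-8u}{8\,d(u)}=p_+(u).
$$

The remaining density, $p_\bullet(u)$, belongs to $(u,\bullet)$.

(b) A $+$ is read if it is the strongest message, or if it is the second strongest and the strongest is patient. The probability is therefore

$$
\int_0^1\left(3u^2+6\cdot\frac{1-u}{2}\cdot u\right)p_+(u)\,du=\int_0^1 3u\,p_+(u)\,du.
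$$

The quadratic $10-15u+6u^2$ has negative discriminant, so for $u\ge0$,

$$
(30-19u+5u^2)\,d(u)-100(6-u)=2u\,(10-15u+6u^2+5u^3)\ge0 .
$$

Thus $p_+(u)\le(30-19u+5u^2)/100$, and the integral is at most $(45-19+\frac{15}{4})/100=0.2975$. ∎

## 3. Running the rule on the graph

The theorem is trivial for $g\le360$, so assume $g>360$. Put

$$
\varepsilon=\frac{20}{g},\qquad \lambda=1-\varepsilon,\qquad k=\left\lfloor\frac{g-3}{2}\right\rfloor .
$$

**Weakening.** We turn a reply $(r,s)$ into a message by the following random procedure.

* With probability $\varepsilon$, ignore the reply and output a *seed*: a message of law $\mu$ conditioned to have strength greater than $\lambda$.
* Otherwise, output a message of strength $\lambda r$. Obtain its symbol from $s$ by a maximal coupling of $p(r)$ with $p(\lambda r)$. Then draw its flag from $\mu$, conditionally on its strength and symbol.

Suppose that $(r,s)$ is distributed as in Lemma 1(a). Then $\lambda r$ is uniform on $[0,\lambda]$, so *the output has law exactly $\mu$*.

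Moreover, *the coupling changes the symbol with probability at most $\varepsilon$*. Indeed, given $r$, this probability is the total variation distance between $p(r)$ and $p(\lambda r)$. As there are three symbols, that distance equals $\max_t|p_t(r)-p_t(\lambda r)|$, so it suffices to check that $|p_t'|\le1$. Write $p_t=N_t/d$, so that $p_t'=(N_t'-p_td')/d$. The bound follows from $-1\le N_t'\le12$, $\;0\le p_td'\le14$ and $d\ge20$.

**Rounds.** Regard each edge as two opposite arcs, and write $xy$ for the arc from $x$ to $y$. For each arc $e$, choose a message $M_0(e)$ of law $\mu$, and choose random numbers $\omega_e$ with which to run the weakening procedure. All these choices are independent.

For $j=0,\dots,k$ and each vertex $v$ with neighbours $a,b,z$, define $M_{j+1}(vz)$ as follows: form the reply of $v$ to $z$ from $M_j(av)$ and $M_j(bv)$, and weaken it using $\omega_{vz}$. *The same $\omega_{vz}$ is used in every round.* In particular, an arc that outputs a seed outputs the same seed every time.

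Call the arc $vz$ *faithful* if $M_k(vz)$ has strength $\lambda r$ and symbol $s$, where $(r,s)$ is the reply of $v$ to $z$ formed from $M_k(av)$ and $M_k(bv)$.

**Lemma 2.**

(a) *For $0\le j\le k$, the three messages $M_j$ entering any vertex are independent and have law $\mu$. In particular, their strengths are almost surely distinct.*

(b) *Each arc fails to be faithful with probability at most $2\varepsilon+\lambda^k$.*

*Proof.* (a) The message $M_j(av)$ depends only on the choices made on the edges of paths of length at most $j+1$ that begin $v,a$. Since $2k+2<g$, these edge sets are disjoint for the three neighbours $a,b,z$ of $v$. So the three messages entering $v$ are independent.

For the same reason, $M_j(av)$, $M_j(bv)$ and $\omega_{vz}$ are independent. If the first two have law $\mu$, then so does $M_{j+1}(vz)$, by Lemma 1(a) and the definition of weakening. Induction on $j$ proves (a).

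(b) We first show that, for every arc $e$ and $0\le j\le k$,

$$
M_j(e)=M_{j+1}(e)\quad\text{unless both have strength at most }\lambda^j. \tag{1}
$$

This is trivial for $j=0$. Assume it for some $j<k$, and suppose that one of $M_{j+1}(e)$ and $M_{j+2}(e)$ has strength greater than $\lambda^{j+1}$. If $e$ outputs a seed, the two messages are equal. Otherwise, every message read in forming that one has strength greater than $\lambda^j$. By (1), $M_j$ and $M_{j+1}$ have the same messages of strength greater than $\lambda^j$, on the same arcs. So the same messages are read in both rounds, and $M_{j+1}(e)=M_{j+2}(e)$. This proves (1).

The strength of $M_k(e)$ is uniform, so (1) gives $\Pr[M_k(e)\ne M_{k+1}(e)]\le\lambda^k$. If $M_k(e)=M_{k+1}(e)$, then $e$ is faithful unless $M_{k+1}(e)$ is a seed or had its symbol changed by the coupling. Each of these two events has probability at most $\varepsilon$. ∎

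## 4. Proof of the theorem

From now on we use only the messages $M_k$. When we say that a vertex *reads* a message, we mean that the reading rule is applied to all three of its incoming messages. Let $D$ be the set of vertices that read a $+$. By Lemmas 1(b) and 2(a),

$$
\mathbb E|D|\le0.2975\,n .
$$

Call a vertex $v$ *good* if

* the six arcs at $v$ are faithful, and
* for any two messages entering $v$, the smaller strength is at most $\lambda^2$ times the larger.

Let $B$ be the set of vertices that are not good. For two independent uniform numbers in $[0,1]$, the ratio of the smaller to the larger is again uniform. So Lemma 2 gives

$$
\mathbb E|B|\le\big(6(2\varepsilon+\lambda^k)+3(1-\lambda^2)\big)\,n\le(18\varepsilon+6\lambda^k)\,n .
$$

**Lemma 3.** *Every good vertex lies in $D$ or has a neighbour in $D$.*

*Proof.* Write $u(xy)$ for the strength of $M_k(xy)$, and $r(xy)$ for the strength of the reply of $x$ to $y$. What a vertex reads does not change if we delete an unread message, or if we add a message weaker than the last one read. Hence:

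> $(*)$ The vertex $x$ leaves the message from $y$ unread if and only if $u(yx)<r(xy)$. In that case, its reply to $y$ is formed from exactly the messages that $x$ reads.

Let $v$ be good and let $z$ be any neighbour. We claim that *exactly one of $v$ and $z$ reads the other's message*. If both did, then $(*)$ and faithfulness would give

$$
u(zv)>r(vz)\ge u(vz)>r(zv)\ge u(zv),
$$

which is absurd. If neither did, they would give

$$
r(vz)>u(zv)=\lambda\,r(zv)>\lambda\,u(vz)=\lambda^2\,r(vz).
$$

This contradicts the goodness of $v$, because $r(vz)$ and $u(zv)$ are the strengths of two messages entering $v$. The claim follows.

There are now three cases.

1. *The vertex $v$ reads a $+$.* Then $v\in D$.
2. *The vertex $v$ reads a $\times$, say from $z$.* By the claim, $z$ does not read the message from $v$. By $(*)$ and faithfulness, this $\times$ was formed from the messages that $z$ reads. So $z$ reads a $+$, and $z\in D$.
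3. *Every message that $v$ reads is a $\bullet$.* Since $v$ reads some but not all of its messages, it has neighbours $b$ and $z$, with $b$ immediately preceding $z$, such that it reads the message from $b$ but not the one from $z$. By $(*)$ and faithfulness, the message from $v$ to $z$ is a $+$. By the claim, $z$ reads it, so $z\in D$. ∎

Thus $D\cup B$ is almost surely a dominating set. Since $k\ge g/2-2$ and $g>360$, we have

$$
\lambda^k\le e^{-\varepsilon k}\le e^{-10+40/g}<e^{-9.8}<\frac1{12000}.
$$

Therefore

$$
\gamma(G)\le\mathbb E|D|+\mathbb E|B|
\le\left(0.2975+\frac{360}{g}+0.0005\right)n
=0.298\,n+\frac{360\,n}{g}. \qquad ∎
$$

**Remark (where the distribution comes from).** The only choice in defining $\mu$ is the patient row $(0,\frac18,\frac38)$. Its sum must be $\frac12$ for the strengths to stay uniform. Its weight is placed mostly on $\bullet$, because a vertex that is still undominated loses least by waiting for a second message. Once this row is fixed, the two identities in the proof of Lemma 1(a) and the condition $p_++p_\times+p_\bullet=1$ are three linear equations, and their solution is $p(u)$.
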